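\documentclass[10pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\K}{\mathbb K}
\newcommand{\Pp}{\mathbb P}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}

\title{Continuity of Lyapunov Exponents without Accessibility}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
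We study how Lyapunov exponents depend on a linear cocycle over a volume preserving partially hyperbolic diffeomorphism, assuming neither accessibility nor center bunching. When stable and unstable disks equidistribute exponentially fast, we prove that the exponents of two-dimensional fiber bunched cocycles are continuous, and that they are pointwise H\"older continuous wherever they are distinct. We also show that, for H\"older cocycles of any dimension, almost every point of every unstable leaf has the same exponents as the volume. The results apply to all ergodic automorphisms of tori and nilmanifolds.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation and main result}

This article is about the stability of Lyapunov exponents. Let $M$ be a closed connected Riemannian manifold, and let $f:M\to M$ be a $C^2$ diffeomorphism preserving an ergodic probability $m$ with smooth positive density. A \emph{cocycle} is a continuous map $A:M\to\GL(d,\K)$, where $\K=\mathbb R$ or $\mathbb C$. Write $A^n(x)=A(f^{n-1}x)\cdots A(x)$, and let $\sigma_1\ge\dots\ge\sigma_d$ denote singular values. The \emph{Lyapunov exponents} of $A$ are the $m$-almost sure limits
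\[
\lambda_k(A)=\lim_{n\to\infty}\frac1n\log\sigma_k(A^n(x)).
\]
One would like to know when a small change of $A$ produces a small change of these numbers.

Among merely continuous cocycles this usually fails \cite{Bochi}. It can fail among H\"older cocycles too, unless they are \emph{fiber bunched}, that is, less distorted than the base map \cite{BV}. Viana conjectured that fiber bunching gives continuity over hyperbolic systems, and Backes--Brown--Butler \cite{BBB} proved this for $d=2$. Their proof depends on the local product structure of the measure, which makes the past and the future of an orbit almost independent.

For a partially hyperbolic map there is no such structure, and continuity is false in general. The center can carry a rotation, and with it the discontinuities that Wang--You found for quasi-periodic cocycles \cite{WY,BPS}. The usual way of excluding this is to assume \emph{accessibility}: any two points are joined by a path made of stable and unstable arcs \cite{ASV}. That assumption leaves out the simplest chaotic examples, the ergodic toral automorphisms with eigenvalues on the unit circle. To our knowledge, it was not known for any of these maps whether fiber bunched cocycles have continuous exponents. We settle this problem for $d=2$, under the following condition on the base, which goes back to Dolgopyat \cite{Dol}.

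Let $f$ be partially hyperbolic, with splitting $TM=E^s\oplus E^c\oplus E^u$. We allow $E^c$ to be trivial. Denote by $W^u(x,r)$ the open ball of radius $r$ in the unstable leaf $W^u(x)$, and by $\Leb^u$ the leaf volume.

\begin{definition}\label{def:equi}
We say that $f$ is \emph{$u$-equidistributing} if there are $C,\gamma>0$ such that
\[
\left|\int\rho\cdot(\phi\circ f^n)\,d\Leb^u-\int\rho\,d\Leb^u\int\phi\,dm\right|\le Ce^{-\gamma n}\norm{\rho}_{\Lip}\norm{\phi}_{\Lip}
\]
for all $x\in M$ and $n\geq0$, every Lipschitz $\phi:M\to\mathbb R$, and every Lipschitz $\rho:W^u(x)\to\mathbb R$ vanishing outside $W^u(x,3)$. We say that $f$ is \emph{equidistributing} if both $f$ and $f^{-1}$ are $u$-equidistributing.
\end{definition}

By a partition of unity, the radius $3$ can be replaced by any other. Fix $\alpha\in(0,1]$, and write $\norm{\cdot}_0$ and $\norm{\cdot}_\alpha$ for the uniform and the H\"older norms. An $\alpha$-H\"older cocycle is \emph{fiber bunched} if, for some $N\ge1$ and all $x\in M$,
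\begin{equation}\label{eq:bunch}
\norm{A^N(x)}\,\norm{A^N(x)^{-1}}\,\max\big\{\norm{D_xf^N|_{E^s}},\norm{(D_xf^N|_{E^u})^{-1}}\big\}^\alpha<1 .
\end{equation}

\begin{maintheorem}\label{thm:A}
Let $f$ be equidistributing, let $A:M\to\GL(2,\K)$ be $\alpha$-H\"older and fiber bunched, and let $R>0$. For cocycles $B$ with $\norm B_\alpha\le R$, and for $k=1,2$, the following hold.
\begin{enumerate}
\item $\lambda_k(B)\to\lambda_k(A)$ as $\norm{B-A}_0\to0$.
\item If $\lambda_1(A)>\lambda_2(A)$, there are $C,\beta,\delta_0>0$ such that
\[
|\lambda_k(B)-\lambda_k(A)|\le C\norm{B-A}_0^{\beta}\qquad\text{whenever }\norm{B-A}_0\le\delta_0 .
\]
\end{enumerate}
\end{maintheorem}

In particular, the exponents are continuous on the whole set of two-dimensional fiber bunched cocycles, in the H\"older topology. There is no irreducibility assumption on $A$. The constants in the second item depend on $A$, and we claim no rate at cocycles with equal exponents.

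\subsection{Exponents along every unstable leaf}

The Oseledets theorem says nothing about a prescribed unstable leaf. The first step towards Theorem~\ref{thm:A} is to show that no leaf is exceptional. This holds in any dimension and needs no bunching.

\begin{maintheorem}\label{thm:B}
Let $f$ be $u$-equidistributing and let $A:M\to\GL(d,\K)$ be H\"older. For every $k$ and every $\varepsilon>0$,
\[
\lim_{N\to\infty}\ \sup_{x\in M}\ \Leb^u\Big\{y\in W^u(x,1):\Big|\frac1n\log\sigma_k(A^n(y))-\lambda_k(A)\Big|>\varepsilon\text{ for some }n\ge N\Big\}=0 .
\]
\end{maintheorem}

\subsection{Examples and applications}

\begin{maintheorem}\label{thm:C}
Every ergodic automorphism of a torus, or of a compact nilmanifold, is equidistributing. Hence it satisfies the conclusions of Theorems~\ref{thm:A} and~\ref{thm:B}.
\end{maintheorem}

A concrete example is the automorphism of $\mathbb T^4$ given by the companion matrix of $t^4-t^3-t^2-t+1$. It has a two-dimensional center, and it is not accessible because $E^s\oplus E^u$ is tangent to a linear foliation. In Section~\ref{sec:ex} we also treat translations on homogeneous spaces, and give an application to Schr\"odinger operators.

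\subsection{Relation with earlier work}

For independent random matrices, continuity is due to Bocker-Neto--Viana \cite{BV} in dimension two and to Avila--Eskin--Viana \cite{AEV} in general. In the same setting, Tall--Viana \cite{TV} obtained a pointwise H\"older estimate for $d=2$. Over hyperbolic maps, besides \cite{BBB}, there is the H\"older continuity theorem of Duarte--Klein--Poletti \cite{DKP} for typical fiber bunched cocycles. We do not know of a previous proof of the second item of Theorem~\ref{thm:A} even for Anosov maps.

Over accessible, center bunched, volume preserving maps, Avila--Santamaria--Viana \cite{ASV} proved that measurable sections invariant under both holonomies are continuous. Backes--Poletti--S\'anchez \cite{BPS} used this to show that having nonzero exponents is an open property there. In our setting Theorem~\ref{thm:B} takes the place of \cite{ASV}. It is an analogue of the theorem of Chaika--Eskin \cite{CE} for the Kontsevich--Zorich cocycle.

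Carrasco--Obata--Saghin--Yang \cite{COSY} study the derivative along a two-dimensional center. They show that when the contracting direction is not invariant under unstable holonomy, holonomy invariant vector fields expand on average along unstable disks. From this they obtain continuity of the center exponents, and a contracting direction at almost every point of every unstable leaf. We use their mechanism in Section~\ref{sec:law}, for the case in which the contracting direction is not holonomy invariant.

The hard case is that of a diagonal cocycle. In \cite{BV,BBB} it is treated by an energy estimate for couplings of stationary measures. We replace that estimate by a count of crossings, made once forward and once backward in time, which needs no product structure. Two standard tools also enter: the avalanche principle of Goldstein--Schlag \cite{GS}, and the nested partitions of Christ \cite{Christ}. Writing the loss of growth as a sum of cancellations over dyadic scales is a familiar device, used for instance in \cite{GS,Sli}.

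\subsection{Organization of the paper}

Section~\ref{sec:prelim} fixes notation. Theorem~\ref{thm:B} is proved in Section~\ref{sec:leaf}. In Section~\ref{sec:law} we deduce that the distribution of the contracting direction along unstable disks either never has atoms or is always a Dirac mass, and we obtain the H\"older estimate in the first case. Section~\ref{sec:diag} deals with the remaining case and finishes the proof of Theorem~\ref{thm:A}. The examples are in Section~\ref{sec:ex}.

\section{Preliminaries}\label{sec:prelim}

The letters $C,c$ denote positive constants that may change from line to line. They may depend on $f$, $A$ and $R$, but never on the perturbation $B$. We write $S_n\phi=\sum_{t=0}^{n-1}\phi\circ f^t$.

\subsection{Partial hyperbolicity and leaf measures}

Partial hyperbolicity means that the splitting is continuous and invariant, that $E^s$ and $E^u$ are nontrivial, and that an iterate of $Df$ contracts $E^s$ and expands $E^u$, in both cases more strongly than it does $E^c$. We use the following classical facts, and their versions for stable leaves \cite{Pesin}.
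\begin{itemize}
\item Compact pieces of unstable leaves vary continuously in the $C^1$ topology. Leaf balls of a given radius have volume bounded away from $0$ and $\infty$.
\item \emph{Bounded distortion.} If the leaf distance $d^u(f^ty,f^ty')$ is at most $10$, the unstable Jacobians of $f^t$ at $y$ and $y'$ have bounded ratio, uniformly in $t\ge0$.
\item \emph{Absolute continuity.} There is a finite cover of $M$ by foliation boxes, with plaques of diameter at most $1$, in which the conditional measures of $m$ have positive, uniformly bounded and uniformly H\"older densities with respect to $\Leb^u$.
\end{itemize}

Let $m_x$ be the probability on $W^u(x,3)$ with density proportional to $3-d^u(x,\cdot)$. It depends continuously on $x$, and $\Leb^u\le Cm_x$ on $W^u(x,2)$.

Approximating by Lipschitz functions, the estimate in Definition~\ref{def:equi} extends to H\"older $\rho$ and $\phi$, with a smaller $\gamma$. Thus a $u$-equidistributing map satisfies
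\begin{align}
\Big|\int\phi\circ f^n\,dm_x-\int\phi\,dm\Big|&\le Ce^{-\gamma n}\norm\phi_\alpha,\label{eq:equi}\\
\Big|\int\phi'\cdot(\phi\circ f^n)\,dm-\int\phi'\,dm\int\phi\,dm\Big|&\le Ce^{-\gamma n}\norm\phi_\alpha\norm{\phi'}_\alpha .\label{eq:mix}
\end{align}
For \eqref{eq:mix}, use a partition of unity and integrate over the plaques of each box. Another consequence of the definition is that the union of the forward iterates of any unstable ball is dense in $M$.

\subsection{Cocycles and holonomies}\label{ss:hol}

The conventions of this subsection and the next one are in force in Sections~\ref{sec:law} and~\ref{sec:diag}, where $f$, $A$ and $B$ are as in Theorem~\ref{thm:A}.

The hypotheses and conclusions of that theorem are unchanged if we pass to an iterate. So we assume that \eqref{eq:bunch} holds with $N=1$, and that $f$ and $f^{-1}$ expand unstable and stable distances, respectively, by a factor of at least $10$. Since $\int\log|\det B|\,dm$ is locally Lipschitz in $B$, we may divide each cocycle by $|\det|^{1/2}$ and assume $|\det A|=|\det B|=1$. The exponents of $B$ are then $\pm\lambda(B)$, where
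\begin{equation}\label{eq:inf}
\lambda(B)=\lim_n\frac1n\int\log\norm{B^n}\,dm=\inf_n\frac1n\int\log\norm{B^n}\,dm\ge0 .
\end{equation}
Set $\delta=\norm{B-A}_0$, which is always taken positive and small, and fix $a\ge1$ with $\norm{A^{\pm1}}_0,\norm{B^{\pm1}}_0\le e^a$.

On the projective line $\Pp=\Pp(\K^2)$ we use the distance $\angle(v,w)=|v\wedge w|/(|v||w|)$, and we use the same letter for a vector and for its line. The function $v\mapsto\log(|B(x)v|/|v|)$ is Lipschitz on $\Pp$, uniformly in $x$ and $B$.

The \emph{inverse cocycle} of $B$ is $x\mapsto B(f^{-1}x)^{-1}$, over $f^{-1}$. Its iterates are denoted by $B^{-n}$. It has the same exponents, and all our hypotheses hold for the inverse cocycles. Stable and unstable holonomies \cite{BGV,ASV} are defined, for $y$ in the corresponding leaf of $x$, by
\[
H^{s,B}_{x,y}=\lim_nB^n(y)^{-1}B^n(x),\qquad H^{u,B}_{x,y}=\lim_nB^{-n}(y)^{-1}B^{-n}(x).
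\]
They satisfy $H_{y,z}H_{x,y}=H_{x,z}$ and $B(y)H_{x,y}=H_{fx,fy}B(x)$.

\begin{lemma}\label{lem:hol}
On pairs at leaf distance at most $10$, the holonomies exist, are continuous, and are bounded uniformly in $B$. Moreover $\norm{H^B_{x,y}-H^A_{x,y}}\le C\delta^{\beta_0}$ on such pairs, for some $\beta_0\in(0,1]$.
\end{lemma}

\begin{proof}
Consider stable leaves, and let $H_n^B=B^n(y)^{-1}B^n(x)$. Then
\[
\norm{H^B_{n+1}-H^B_n}\le C\,d(f^nx,f^ny)^\alpha\prod_{t<n}\norm{B(f^ty)^{-1}}\,\norm{B(f^tx)}\le C\theta^n
\]
for some $\theta<1$. Indeed, $\norm B_\alpha$ is bounded, \eqref{eq:bunch} is a strict inequality between continuous functions, $\delta$ is small, and the two orbits approach each other at a uniform rate. Also $\norm{H_n^B-H_n^A}\le Cn\delta e^{2an}$. Take $n=\lfloor\log(1/\delta)/4a\rfloor$.
\end{proof}

A nonzero vector field $v$ on an unstable leaf is \emph{$B$-flat} if $v(y')=H^{u,B}_{y,y'}v(y)$ for all $y,y'$. We write $v_t(y)=B^t(y)v(y)$. The \emph{image field} $v_t\circ f^{-t}$ is again $B$-flat.

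We also need fields defined on all of $M$. In each box of our finite cover, take a transversal and a Borel vector field on it, and extend this field along the plaques by holonomy. At a point of $M$, use the first box that contains it. We call the result \emph{piecewise $B$-flat}. The same definitions can be made along stable leaves.

\subsection{Nested partitions of a leaf}

The next lemma is a substitute for a Markov partition. The construction is that of \cite{Christ}.

\begin{lemma}\label{lem:cells}
For every unstable leaf $W$ and every $T\geq0$ there are countable Borel partitions $\cQ_0,\dots,\cQ_T$ of $W$, each refining the previous one, with the following property. Every cell $Q\in\cQ_t$ has a center $z$ such that
\[
W^u(f^tz,1/3)\subset f^tQ\subset W^u(f^tz,2).
\]
Consequently there is $C_0$, depending only on $f$, such that for every Borel set $X\subset f^tW$,
\begin{equation}\label{eq:cell}
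\Leb^u(Q\cap f^{-t}X)\le C_0\,m_{f^tz}(X)\,\Leb^u(Q).
\end{equation}
\end{lemma}

\begin{proof}
Let $d_t(y,y')=d^u(f^ty,f^ty')$, so that $d_{t+1}\ge10d_t$. Choose a maximal $1$-separated set $Z_t$ for $d_t$, and a Borel nearest point map $\pi_t:W\to Z_t$. Let $\cQ_t$ consist of the fibers of $\Pi_t=\pi_t\circ\dots\circ\pi_T$, and put $\Pi_{T+1}=\mathrm{id}$. Summing a geometric series gives $d_t(y,\Pi_ty)\le10/9$ and $d_t(y,\Pi_{t+1}y)\le1/9$. If $z\in Z_t$ and $d_t(y,z)<1/3$, then $d_t(\Pi_{t+1}y,z)<1/2$, so $\Pi_ty=z$. This proves the inclusions, and \eqref{eq:cell} follows by bounded distortion.
\end{proof}

A ball $W^u(x,3)$ meets a bounded number of cells of $\cQ_0$. Hence, to bound the $m_x$-measure of a set up to a constant, it suffices to bound its probability in each such cell, for the normalized leaf volume. Applying \eqref{eq:cell} to image fields and integrating over plaques, we also obtain the following.

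\begin{corollary}\label{cor:global}
Let $P\subset M\times\Pp$ be a Borel set such that $m_x\{y:(y,v(y))\in P\}\le p$ for every $x$ and every $B$-flat field $v$ on $W^u(x)$. Then every piecewise $B$-flat field satisfies $m\{y:(f^ty,v_t(y))\in P\}\le Cp$ for all $t\ge0$.
\end{corollary}

\section{Exponents along every unstable leaf}\label{sec:leaf}

In this section we prove Theorem~\ref{thm:B}. A block of $\ell$ consecutive matrices is equidistributed along a given disk once it starts after a fixed multiple of $\ell$. We therefore cut time into blocks of geometrically growing length. To control all of them at once, we need deviations that are summable over dyadic scales.

Fix $K$ such that $\log\norm{\Lambda^kA^n}$ has $\alpha$-H\"older norm at most $e^{Kn}$, for all $k$ and all $n\ge1$.

\subsection{Summable deviations}

\begin{lemma}\label{lem:sum}
Let $g_n=\log\norm{\Lambda^kA^n}$ and $\Sigma_k=\lambda_1(A)+\dots+\lambda_k(A)$. For every $\varepsilon>0$,
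\[
\sum_{j\ge0}m\big\{|2^{-j}g_{2^j}-\Sigma_k|>\varepsilon\big\}<\infty .
\]
\end{lemma}

\begin{proof}
The functions $Y_i=2^{-i-1}(g_{2^i}+g_{2^i}\circ f^{2^i}-g_{2^{i+1}})$ are nonnegative and uniformly bounded. Their integrals $\Delta_i$ are the decrements of the sequence $2^{-i}\int g_{2^i}\,dm$, which converges to $\Sigma_k$. So $\sum_i\Delta_i<\infty$. By induction on $j$,
\begin{equation}\label{eq:dyadic}
2^{-j}g_{2^j}=2^{-j}S_{2^j}g_1-\sum_{i<j}\ \frac1{2^{j-i-1}}\sum_{0\le l<2^{j-i-1}}Y_i\circ f^{l2^{i+1}} .
\end{equation}
The covariance of $Y_i$ and $Y_i\circ f^{l2^{i+1}}$ has absolute value at most $\int Y_i^2\,dm\le C\Delta_i$. For $l\ge4K/\gamma$ it is at most $Ce^{-\gamma l2^i}$, by \eqref{eq:mix}. Put $b_i^2=\Delta_i+e^{-\gamma2^i}$, so that $(b_i)$ is square summable. The $i$-th average in \eqref{eq:dyadic} has variance at most $C2^{i-j}b_i^2$. Hence the standard deviation of $2^{-j}g_{2^j}$ is at most
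\[
C2^{-j/2}+C\sum_{i<j}2^{(i-j)/2}b_i .
\]
This is square summable in $j$, by Young's convolution inequality. Chebyshev's inequality finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}

Take $\varepsilon>0$ so small that distinct exponents of $A$ differ by at least $30\varepsilon$. Call a time interval $[t,t+\ell)$ \emph{typical} for $y$ if
\[
\big|\log\norm{\Lambda^kA^\ell(f^ty)}-\ell\,\Sigma_k\big|\le\varepsilon\ell\qquad\text{for all }k.
\]
Compose $2^{-j}g_{2^j}-\Sigma_k$ with a Lipschitz cutoff that vanishes on $[-\varepsilon/2,\varepsilon/2]$ and equals $1$ outside $[-\varepsilon,\varepsilon]$. By \eqref{eq:equi} and Lemma~\ref{lem:sum}, there is a summable sequence $(p_j)$ such that
\[
m_x\{y:[t,t+2^j)\text{ is not typical}\}\le p_j\qquad\text{for all }x\text{ and all }t\ge(2K/\gamma)2^j .
\]
Fix an integer $r\ge\max\{1+4K/\gamma,1/\varepsilon\}$. Let $\mathcal G_J$ be the set of points for which $[l2^j,(l+1)2^j)$ and $[l2^j,(l+2)2^j)$ are typical whenever $j\ge J$ and $r-1\le l<2r$. Then $\inf_xm_x(\mathcal G_J)\to1$ as $J\to\infty$.

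Take $J$ large and $y\in\mathcal G_J$. The \emph{blocks} $[l2^j,(l+1)2^j)$, with $j\ge J$ and $r\le l<2r$, tile $[t_0,\infty)$, where $t_0=r2^J$. We claim that for every endpoint $t$ of a block and every $k$,
\begin{equation}\label{eq:blocks}
(\Sigma_k-10\varepsilon)(t-t_0)\le\log\norm{\Lambda^kA^{t-t_0}(f^{t_0}y)}\le(\Sigma_k+\varepsilon)(t-t_0).
\end{equation}
The upper bound is submultiplicativity. The lower bound is clear for $k=0$ and $k=d$. Since the middle term is concave in $k$, it remains to consider indices with $\lambda_k(A)>\lambda_{k+1}(A)$. For these we use a form of the avalanche principle.

Let $G$ and $G'$ be the products of $\Lambda^kA$ over two consecutive blocks, of lengths $\ell$ and $\ell'\in\{\ell,2\ell\}$. Then
\begin{equation}\label{eq:av}
\sigma_2(G)\le e^{-26\varepsilon\ell}\norm G,\qquad\norm{G'G}\ge e^{-8\varepsilon\ell}\norm{G'}\norm G .
\end{equation}
The first inequality follows from typicality for $k-1$, $k$ and $k+1$. The second is immediate if $\ell'=\ell$. If $\ell'=2\ell$, let $G''$ be the product over the block preceding that of $G$. The three blocks together form a typical interval, and $\norm{G'G}\ge\norm{G'GG''}/\norm{G''}$.

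Let $u$ be a unit vector along the longest axis of the image of the unit ball by $G$. By \eqref{eq:av}, $|G'u|\ge(e^{-8\varepsilon\ell}-e^{-26\varepsilon\ell})\norm{G'}$. Suppose a unit vector $v$ satisfies $|Gv|\ge\frac12e^{-8\varepsilon\ell}\norm G$. Then the component of $v'=Gv/|Gv|$ orthogonal to $u$ has length at most $2e^{-18\varepsilon\ell}$. As $J$ is large, it follows that
\[
|G'v'|\ge\tfrac12e^{-8\varepsilon\ell}\norm{G'}\ge\tfrac12e^{-8\varepsilon\ell'}\norm{G'} .
\]
Start with the vector most expanded by the first block. By induction, it is expanded by at least $e^{(\Sigma_k-10\varepsilon)\ell}$ on every block of length $\ell$. This proves \eqref{eq:blocks}.

Every $n\ge t_0$ is within $n/r\le\varepsilon n$ of an endpoint. So on $\mathcal G_J$ we have $|\log\norm{\Lambda^kA^n}-n\Sigma_k|\le C(t_0+\varepsilon n)$ for all $k$, with $C$ depending only on $A$. Subtracting the estimates for $k$ and $k-1$, and recalling that $\varepsilon$ is arbitrary, we obtain the theorem.\qed

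\section{The law of the contracting direction}\label{sec:law}

In this section and the next one, until the final proof, we assume that $\lambda:=\lambda(A)>0$. Our goal here is to separate two cases and to treat the easier one.

\subsection{A dichotomy}

Let $\Omega$ be the invariant set of points $y$ with $\frac1n\log\norm{A^n(y)}\to\lambda$. When $\norm{A^n(y)}>1$, let $s_n(y)\in\Pp$ be the direction most contracted by $A^n(y)$. For a unit vector $v$,
\begin{equation}\label{eq:angle}
|A^n(y)v|\ge\norm{A^n(y)}\,\angle(v,s_n(y)).
\end{equation}
Using this for $A^{n+1}$ and $v=s_n$ gives $\angle(s_n,s_{n+1})\le C\norm{A^n}^{-2}$. So $s=\lim s_n$ exists on $\Omega$. Inequality \eqref{eq:angle} also shows that $A(y)s(y)=s(fy)$, and that $H^{s,A}_{y,y'}s(y)=s(y')$ for $y'\in W^s(y)$. Almost everywhere, $s$ is the contracting Oseledets direction.

By Theorem~\ref{thm:B}, $m_x(\Omega)=1$ for every $x$, and $s_n\to s$ in $m_x$-probability, \emph{uniformly in $x$}. Let $\eta_x$ be the law of $H^{u,A}_{y,x}s(y)\in\Pp$, where $y$ has law $m_x$.

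\begin{proposition}\label{prop:dich}
The map $x\mapsto\eta_x$ is continuous, and one of the following holds.
\begin{enumerate}
\item No $\eta_x$ has an atom.
\item There is a continuous line field $e^s$ on $M$, invariant under $A$ and under both of its holonomies, which agrees with $s$ almost everywhere on every unstable leaf.
\end{enumerate}
\end{proposition}

\begin{proof}
For a continuous function $\phi$ on $\Pp$, the integral
\[
\int\min\{1,\log\norm{A^n(y)}\}\ \phi\big(H^{u,A}_{y,x}s_n(y)\big)\,dm_x(y)
\]
is continuous in $x$, and it converges uniformly to $\int\phi\,d\eta_x$. This proves continuity. In particular, the set $Z$ of points $x$ for which $\eta_x$ is a Dirac mass is closed.

Suppose that some $\eta_x$ has an atom. Then $s$ is invariant under unstable holonomy on a compact set $X\subset W^u(x)$ of positive volume. Given $\varepsilon>0$, take a neighborhood $U$ of $X$ in the leaf with $\Leb^u(U\setminus X)\le\varepsilon\Leb^u(X)$. Consider the balls of radius $3$ around a maximal $1$-separated subset of $f^nX$. They cover $f^nX$ with bounded multiplicity, and for large $n$ they lie in $f^nU$. By bounded distortion, the center $z$ of one of them has $m_z(f^nX)\ge1-C\varepsilon$. So $\eta_z$ has an atom of at least this mass. Letting $\varepsilon\to0$ and taking a limit point, we find that $Z\ne\emptyset$.

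If $z\in Z$, then $s$ is holonomy invariant on a full measure subset of $f^nW^u(z,3)$. Hence $f^nW^u(z,1)\subset Z$ for all $n\ge1$. So $Z$ is dense, and $Z=M$.

Write $\eta_x=\delta_{e^s(x)}$. The field $e^s$ is continuous. Comparing overlapping balls in a leaf shows that it is invariant under unstable holonomy. It therefore agrees with $s$ almost everywhere on each unstable leaf, and so $m$-almost everywhere. Invariance under $A$ and under stable holonomy passes from $s$ to $e^s$, by continuity and by absolute continuity of the stable foliation.
\end{proof}

In the first case we call $A$ \emph{non-atomic}.

\subsection{Large deviations for flat fields}

\begin{lemma}\label{lem:LD}
There are $\varepsilon_0>0$ and $N_0$ with the following property. Let $N\ge N_0$, and let $\mathcal V$ be a family of $B$-flat fields that is closed under taking image fields. Suppose that for all $v\in\mathcal V$ and all $x$ in the leaf of $v$,
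\begin{equation}\label{eq:EA}
m_x\{|v_N|<e^{\lambda N/2}|v|\}\le\varepsilon_0 .
\end{equation}
Then $m_x\{|v_n|<e^{\lambda n/4}|v|\}\le Ce^{-cn}$ for all such $v,x$ and all $n\ge0$. The constants depend on $N$, but not on $B$ or $\mathcal V$, and $B=A$ is allowed.
\end{lemma}

\begin{proof}
Use Lemma~\ref{lem:cells} with $T=n$, and work in a cell of $\cQ_0$. For $1\le k\le q:=\lfloor n/N\rfloor$, let $X_k=\log(|v_{kN}|/|v_{(k-1)N}|)$. Call a cell of $\cQ_{kN}$ \emph{slow} if $X_k<\lambda N/3$ at one of its points. By Lemma~\ref{lem:hol}, the oscillation of $X_k$ on such a cell is bounded independently of $N$. So for $N_0$ large, $X_k<\lambda N/2$ on the whole of a slow cell. By \eqref{eq:cell} and \eqref{eq:EA}, the conditional probability of lying in a slow cell of $\cQ_{kN}$, given $\cQ_{(k-1)N}$, is at most $C_0\varepsilon_0$.

Choose $\kappa>0$ with $(1-\kappa)\lambda/3-\kappa a\ge7\lambda/24$. The probability of at least $\kappa q$ slow steps is at most $2^q(C_0\varepsilon_0)^{\kappa q}$, which is at most $2^{-q}$ for $\varepsilon_0$ small. With fewer slow steps, $\log(|v_n|/|v|)\ge7\lambda qN/24-aN$, and this exceeds $\lambda n/4$ for large $n$.
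\end{proof}

\subsection{The non-atomic case}

\begin{proposition}\label{prop:nonat}
If $A$ is non-atomic, then $|\lambda(B)-\lambda|\le C\delta^c$.
\end{proposition}

\begin{proof}
By continuity and compactness, the $\eta_x$-measure of a ball in $\Pp$ tends to zero with its radius, uniformly in $x$ and in the center of the ball. Together with the uniform convergence $s_n\to s$, Theorem~\ref{thm:B} and \eqref{eq:angle}, this gives $N\ge N_0$ such that
\[
m_x\{|A^Nv|<2e^{\lambda N/2}|v|\}\le\varepsilon_0
\]
for all $x$ and all $A$-flat fields $v$. By Lemma~\ref{lem:hol}, \eqref{eq:EA} holds for all $B$-flat fields when $\delta$ is small. So Lemma~\ref{lem:LD} applies to all flat fields of $A$ and of $B$.

Let $v$ be piecewise $A$-flat and $w$ piecewise $B$-flat, and write $v_t=A^tv$ and $w_t=B^tw$. Put $n=\lfloor\log(1/\delta)/3a\rfloor$. For unit vectors $v',w'$,
\[
|A^nv'\wedge B^nw'|\le1+n\delta e^{2an}\le2 .
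\]
Let $t\ge n$. By Lemma~\ref{lem:LD} and Corollary~\ref{cor:global}, both vectors grow by a factor of at least $e^{\lambda n/4}$ between the times $t-n$ and $t$, outside a set of measure $Ce^{-cn}$. Off that set, $\angle(v_t,w_t)\le2e^{-\lambda n/2}$. Hence $\int\angle(v_t,w_t)\,dm\le C\delta^c$. Summing the increments of $\log|v_t|$ and $\log|w_t|$, we get
\[
\limsup_{T\to\infty}\frac1T\int\big|\log|v_T|-\log|w_T|\big|\,dm\le C\delta^c .
\]
Apply this to the fields $v^i,w^i$ that equal the $i$-th coordinate vector on the transversals, for $i=1,2$. Up to bounded errors, $\log\norm{A^T}=\max_i\log|v^i_T|$ and $\log\norm{B^T}=\max_i\log|w^i_T|$. The result follows from \eqref{eq:inf}.
\end{proof}

\section{The diagonal case}\label{sec:diag}

This section is devoted to the following result.

\begin{proposition}\label{prop:diag}
If neither $A$ nor its inverse cocycle is non-atomic, then $|\lambda(B)-\lambda|\le C\delta^c$.
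\end{proposition}

We will see that $A$ preserves two continuous line fields, one expanded and the other contracted on average. Under $B$, a vector seldom travels from the first to the second. This is not enough, because a vector that arrives could stay for a very long time. We show that every such trip forces one of two unlikely events: one at each earlier time spent near the expanded line, or one at the later time that we are looking at.

\subsection{The height of a vector}

Proposition~\ref{prop:dich}, applied to $A$ and to its inverse cocycle, gives continuous line fields $e^s$ and $e^u$, both invariant under $A$ and under its two holonomies. Almost everywhere they are the two Oseledets directions. The set where they coincide is closed, invariant, and a union of unstable leaves. If it were nonempty it would be dense, hence equal to $M$. So $\K^2=e^u(x)\oplus e^s(x)$ for every $x$, with angle bounded below.

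Let $\psi=\log\norm{A|_{e^u}}$, $\chi=\log\norm{A|_{e^s}}$ and $\varphi=\psi-\chi$. Then $\int\psi\,dm=\lambda$. Since $|\det A|=1$,
\begin{equation}\label{eq:cob}
S_n\varphi=2S_n\psi+O(1)=-2S_n\chi+O(1),
\end{equation}
uniformly in $n$. Define the large number $L$ by
\[
e^{-12L}=\delta^{\beta_0},
\]
so that $\delta\le e^{-12L}$. It suffices to prove that $|\lambda(B)-\lambda|\le Ce^{-cL}$. Consider the sets
\begin{align*}
X^+&=\{y:S_n\varphi(y)\le\lambda n/4-L/2\text{ for some }n\ge0\},\\
X^-&=\{y:S_n\varphi(f^{-n}y)\le\lambda n/4-L/2\text{ for some }n\ge0\}.
\end{align*}

\begin{lemma}\label{lem:X}
We have $m_x(X^+)\le Ce^{-cL}$ for every $x$, and $m(X^\pm)\le Ce^{-cL}$.
\end{lemma}

\begin{proof}
The angle between $e^u$ and $s=e^s$ is bounded below. So, by Theorem~\ref{thm:B} and \eqref{eq:angle}, the $A$-flat fields along $e^u$ satisfy \eqref{eq:EA} for large $N$. Lemma~\ref{lem:LD} gives $m_x\{S_n\psi<\lambda n/4\}\le Ce^{-cn}$. The inequality defining $X^+$ implies that $n\ge cL$ and, by \eqref{eq:cob}, that $S_n\psi<\lambda n/4$. Sum over $n$, and then integrate over plaques. For the inverse cocycle, $\varphi$ becomes $\varphi\circ f^{-1}$ and $X^+$ becomes $X^-$.
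\end{proof}

For $v=v^u+v^s\in e^u(x)\oplus e^s(x)$, define the \emph{height}
\[
h(x,v)=\log\frac{|v^s|}{|v^u|}\in[-\infty,+\infty].
\]
The matrix $A(x)$ lowers heights by exactly $\varphi(x)$. A vector with $|h|\le11L$ has both components of length at least $\frac12e^{-11L}|v|$. Therefore, if either $|h(x,v)|\le11L$ or $|h(fx,B(x)v)|\le11L$, then
\begin{equation}\label{eq:step}
|h(fx,B(x)v)-h(x,v)+\varphi(x)|\le C\delta e^{11L}\le\lambda/8 .
\end{equation}
Write $[\,\cdot\,]_H$ for truncation to the interval $[-H,H]$. Since $|v^s|/(|v^u|+|v^s|)$ is a uniformly Lipschitz function on $\Pp$,
\begin{equation}\label{eq:trunc}
\big|[h(x,v)]_H-[h(x,w)]_H\big|\le Ce^H\angle(v,w).
\end{equation}
The holonomies of $A$ over distances at most $10$ shift heights by bounded amounts. By \eqref{eq:trunc} and Lemma~\ref{lem:hol}, we conclude:
\begin{equation}\label{eq:bdd}
\parbox{0.8\textwidth}{$[h]_{11L}$ changes by at most $C$ under one step of $B$, and under a holonomy of $B$ over a distance at most $10$.}
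\end{equation}

\subsection{Counting crossings}

An \emph{upcrossing} of an interval $[p,q]$ by a finite sequence $(a_t)$ in $[-\infty,+\infty]$ is a pair of times $t<t'$ with $a_t\le p$ and $a_{t'}\ge q$. Let $U^+(a)$ be the largest number of upcrossings of $[L,4L]$ occupying disjoint time intervals. Let $U^-(a)$ be the same number for $[-4L,-L]$. We say that $(a_t)$ \emph{tracks} $(h_t)$ if $|[a_t]_{6L}-[h_t]_{6L}|\le1$ for all $t$.

\begin{definition}
Given $(y,v)\in M\times\Pp$, put $h_t=h(f^ty,B^t(y)v)$ for $t\in\mathbb Z$.
\begin{itemize}
\item $(y,v)$ is \emph{forward bad} if $h_0\le-6L$ and, for some $n\ge0$, a sequence $a$ tracking $(h_0,\dots,h_n)$ has $U^+(a)>\frac12U^-(a)$.
\item $(y,v)$ is \emph{backward bad} if $h_0\ge6L$ and, for some $n\ge0$, a sequence $a$ tracking $(h_{-n},\dots,h_0)$ has $U^-(a)>\frac12U^+(a)$.
\end{itemize}
\end{definition}

Passing to the inverse cocycle reverses time and changes the sign of $h$. This exchanges $U^+$ with $U^-$, and forward bad pairs with backward bad ones. Observe that a sequence going from below $-4L$ to above $4L$ has $U^\pm\ge1$. It must then satisfy at least one of the two inequalities in the definition.

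\begin{lemma}\label{lem:cross}
For every $x$ and every $B$-flat field $v$ on $W^u(x)$,
\[
m_x\{y:(y,v(y))\text{ is forward bad}\}\le Ce^{-cL}.
\]
\end{lemma}

\begin{proof}
It suffices to obtain a bound independent of $T$ when only $n\le T$ is allowed in the definition. Take the partitions of Lemma~\ref{lem:cells}, and work in a cell of $\cQ_0$. Let $h_t(y)=h(f^ty,v_t(y))$, and let $b_t(y)$ be the value of $[h_t]_{11L}$ at the center of the cell of $\cQ_t$ containing $y$. Then $b_t$ is $\cQ_t$-measurable. By \eqref{eq:bdd} there is $C_1$, independent of $L$, such that
\[
|b_t-[h_t]_{11L}|\le C_1,\qquad|b_{t+1}-b_t|\le C_1 .
\]

We define a sequence of \emph{trials}. A trial begins at the first time, after the end of the previous trial if there is one, at which $|b_t-2L|\le C_1$. It ends at the first later time with $b_t\ge3L$, in which case it is a \emph{success}, or with $b_t\le-5L$, in which case it is a \emph{failure}. The beginnings and the ends are stopping times for $(\cQ_t)$.

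Suppose a trial begins at time $\sigma$ and succeeds at time $\sigma+k$. Between these times $|h_t|\le6L$, and $h_{\sigma+k}-h_\sigma\ge L/2$. By \eqref{eq:step}, $S_k\varphi(f^\sigma y)\le\lambda k/8-L/2$, so $f^\sigma y\in X^+$. By \eqref{eq:cell} and Lemma~\ref{lem:X}, each trial succeeds with conditional probability at most $p=Ce^{-cL}$, given the cell at its beginning. Hence the event that, for some $j\ge1$, at least $j/3$ of the first $j$ trials succeed has probability at most
\[
\sum_{j\ge1}2^jp^{j/3}\le Ce^{-cL}.
\]

Take $y$ outside this event with $h_0(y)\le-6L$, and let $a$ track $(h_0,\dots,h_n)$. Let $j$ be the number of trials begun by time $n$, and let $\nu\le j/3$ be the number of successes by that time.

During an upcrossing of $[L,4L]$ by $a$, the sequence $b$ goes from below $2L-C_1$ to above $3L$. Consider the first time in it with $b\ge3L$, and the last earlier time with $|b-2L|\le C_1$. At the latter time a trial begins or is in progress, and at the former it succeeds. Thus $U^+(a)\le\nu$.

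At least $j-\nu$ trials either come first or follow a failure. At time $0$, and at the end of a failure, we have $a\le-4L$. At the beginning of a trial we have $a\ge-L$. Thus
\[
U^-(a)\ge j-\nu\ge2\nu\ge2U^+(a),
\]
and $(y,v(y))$ is not forward bad.
\end{proof}

\subsection{Proof of Proposition \ref{prop:diag}}

Let $v$ be a piecewise $B$-flat field making an angle at most $Ce^{-12L}$ with $e^u$ on the transversals. Let $w$ be a piecewise $B$-flat field along \emph{stable} plaques that lies in $e^s$ on the transversals. By Lemma~\ref{lem:hol}, on all of $M$,
\[
\angle(v,e^u)\le Ce^{-12L},\qquad\angle(w,e^s)\le Ce^{-12L}.
\]
For $y\in M$, write $h_t=h(f^ty,v_t(y))$. We call a time $t\ge0$ \emph{low} if $h_t\le-6L$, \emph{high} if $h_t\ge9L$, and \emph{intermediate} otherwise. Note that $h_0\le-11L$. A set of times $\mathcal T(y)$ is \emph{rare} if
\[
\limsup_{T\to\infty}\frac1T\int\#\big(\mathcal T(y)\cap[0,T)\big)\,dm(y)\le Ce^{-cL}.
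\]
For example, the times with $f^ty\in X^+\cup X^-$ are rare.

\begin{claim}\label{cl:mid}
Intermediate times are rare.
\end{claim}

\begin{proof}
Call $t$ a \emph{descent} if it is the first time with $h\le-7L$ after some time with $h\ge10L$. Before the first descent, and between any two descents, the height goes from at most $-7L$ to at least $10L$. Let $\sigma$ be the last time with $h\le-7L$ before it gets there. By \eqref{eq:bdd} and \eqref{eq:step}, $f^\sigma y\in X^+$. So descents are rare.

Put $n_L=\lceil200L/\lambda\rceil$, and let $t\ge n_L$ be an intermediate time with $f^ty\notin X^+\cup X^-$. As long as the heights remain in $[-11L,11L]$, inequality \eqref{eq:step} gives
\[
h_{t-n}>h_t-L/2+\lambda n/8,\qquad h_{t+n}<h_t+L/2-\lambda n/8 .
\]
Going backward from $t$, the height therefore reaches $10L$ within $n_L$ steps, staying above $-7L$. Going forward, it falls to $-7L$ within $n_L$ steps. So there is a descent in $(t,t+n_L]$. The factor $n_L$ is absorbed by decreasing $c$.
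\end{proof}

\begin{claim}\label{cl:high}
High times are rare.
\end{claim}

\begin{proof}
Call $t$ \emph{marked} if it is intermediate, or if $(f^ty,v_t)$ is forward bad. Marked times are rare, by Claim~\ref{cl:mid}, Lemma~\ref{lem:cross} and Corollary~\ref{cor:global}. Put $\kappa=\lambda/(64a)$, and consider the following conditions on a time $k$:
\begin{enumerate}
\item[(i)] time $0$ is not marked;
\item[(ii)] $f^ky\notin X^-$, and $(f^ky,w(f^ky))$ is not backward bad;
\item[(iii)] for every $0\le j<k$, there are at most $\kappa(k-j)$ marked times in $[j,k)$.
\end{enumerate}
Condition (i) fails only on a set of points of measure at most $Ce^{-cL}$. The times at which (ii) fails are rare, by Lemma~\ref{lem:X}, by Lemma~\ref{lem:cross} and Corollary~\ref{cor:global} for the inverse cocycle, and by invariance of $m$. The number of $k<T$ at which (iii) fails is at most $1/\kappa$ times the number of marked times below $T$. This is the one-sided maximal inequality: select violating intervals greedily, starting from the right. It is therefore enough to show that no high time satisfies all three conditions.

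Suppose that a high time $k$ does. By (i), there is a last time $k'<k$ that is low and not marked. Every time in $(k',k)$ is high or marked. At a high time $t$, the increment $\log(|v_{t+1}|/|v_t|)$ is at most $\chi(f^ty)+\lambda/32$. At any time it is at most $\chi(f^ty)+2a$. Since $f^ky\notin X^-$, \eqref{eq:cob} gives
\[
S_{k-j}\chi(f^jy)\le C+L/4-\lambda(k-j)/8 .
\]
Normalize so that $|v_k|=1$. Using (iii), we obtain
\begin{equation}\label{eq:back}
|v_j|\ge c\,e^{-L/4}e^{\lambda(k-j)/16}\qquad\text{for }k'\le j\le k .
\end{equation}

Let $w_k$ be a unit vector along $w(f^ky)$, and let $w_j=B^{j-k}(f^ky)w_k$. As $k$ is high, $\angle(v_k,w_k)\le Ce^{-9L}$. As $|\det B|=1$,
\[
\angle(v_j,w_j)=\frac{\angle(v_k,w_k)}{|v_j||w_j|}.
\]
We check by descending induction that $|w_j|\ge\frac12|v_j|$ for $k'\le j\le k$. Whenever this holds at a time $i$, \eqref{eq:back} gives
\begin{equation}\label{eq:shadow}
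\angle(v_i,w_i)\le Ce^{-8L}e^{-\lambda(k-i)/8}.
\end{equation}
If it holds for all $i\in(j,k]$, then
\[
\Big|\log\frac{|w_j|}{|v_j|}\Big|\le C\sum_{j<i\le k}\angle(v_i,w_i)\le Ce^{-8L}<\log2,
\]
which completes the induction. So \eqref{eq:shadow} holds on all of $[k',k]$.

By \eqref{eq:trunc} with $H=6L$, the sequence $a=(h_{k'},\dots,h_k)$ tracks the heights of $w_{k'},\dots,w_k$. The height of $w_k$ exceeds $6L$, so (ii) gives $U^-(a)\le\frac12U^+(a)$. The time $k'$ is low and not marked, so $U^+(a)\le\frac12U^-(a)$. Hence $U^+(a)=U^-(a)=0$. This is impossible, because $h_{k'}\le-6L$ and $h_k\ge9L$.
\end{proof}

At a low time, the increment of $\log|v_t|$ differs from $\psi(f^ty)$ by at most $Ce^{-6L}$. At any time it differs by at most $2a$. The two claims give
\[
\limsup_{T\to\infty}\frac1T\int\big|\log|v_T|-S_T\psi\big|\,dm\le Ce^{-cL}.
\]
Choose Borel unit vectors $u^+\in e^u$ and $u^-\in e^s$ on the transversals. Apply the last estimate to the fields $v^1$ and $v^2$ determined by $u^+$ and by $u^++e^{-12L}u^-$. They form a frame, and
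\[
\log\norm{B^T}=\max_i\log|v^i_T|+O(L),
\]
uniformly in $T$. Since $\int\psi\,dm=\lambda$, formula \eqref{eq:inf} gives $|\lambda(B)-\lambda|\le Ce^{-cL}$.\qed

\subsection{Proof of Theorem \ref{thm:A}}

Make the reductions of Subsection~\ref{ss:hol}. If $\lambda(A)=0$, continuity at $A$ follows from \eqref{eq:inf}, which shows that $\lambda$ is nonnegative and upper semicontinuous. Suppose that $\lambda(A)>0$. If $A$ or its inverse cocycle is non-atomic, apply Proposition~\ref{prop:nonat} to that cocycle. Otherwise apply Proposition~\ref{prop:diag}. In every case $|\lambda(B)-\lambda(A)|\le C\delta^c$, which proves both items.\qed

\section{Examples}\label{sec:ex}

\subsection{Affine maps}

Let $G$ be a connected Lie group with a right invariant metric, let $\Gamma$ be a cocompact lattice, and let $m$ be the Haar probability on $M=G/\Gamma$. An \emph{affine map} has the form $f(g\Gamma)=g_0\tau(g)\Gamma$, where $\tau$ is an automorphism of $G$ with $\tau(\Gamma)=\Gamma$. With $D=\mathrm{Ad}(g_0)\circ D_e\tau$, it satisfies
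\[
f(\exp(\xi)x)=\exp(D\xi)f(x).
\]
We have $|\det D|=1$. So if $D$ has an eigenvalue off the unit circle, then $f$ is partially hyperbolic, with the splitting given by the moduli of the eigenvalues. The next proposition is the thickening argument of Margulis, see \cite{KM}.

\begin{proposition}\label{prop:affine}
If such a map is exponentially mixing for Lipschitz functions, then it is equidistributing.
\end{proposition}

\begin{proof}
The hypotheses also hold for $f^{-1}$, so we only consider unstable leaves. By a partition of unity, we may assume that $\rho$ is supported in a disk of small fixed radius. The map $(\xi,y)\mapsto\exp(\xi)y$, with $\xi\in E^s\oplus E^c$ small and $y$ in a slightly larger disk, is a chart of $M$. In it, $dm=J\,d\xi\,d\Leb^u$, and the chart and $J$ are uniformly smooth.

Let $b_r\geq0$ be a rescaled bump function of integral one, supported in $\{|\xi|<r\}$, and set $\tilde\rho=b_r(\xi)\rho(y)/J$. Then $\int\tilde\rho\,dm=\int\rho\,d\Leb^u$, and $\norm{\tilde\rho}_{\Lip}\le Cr^{-q}\norm\rho_{\Lip}$ with $q=\dim M+1$. For $n\ge1$ and $\xi\in E^s\oplus E^c$ we have $|D^n\xi|\le Cn^q|\xi|$. Hence
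\[
\Big|\int\tilde\rho\cdot(\phi\circ f^n)\,dm-\int\rho\cdot(\phi\circ f^n)\,d\Leb^u\Big|\le Cn^qr\,\norm\rho_0\norm\phi_{\Lip}.
\]
If $\gamma_0$ is the rate of mixing, the first integral is within $Cr^{-q}e^{-\gamma_0n}\norm\rho_{\Lip}\norm\phi_{\Lip}$ of $\int\tilde\rho\,dm\int\phi\,dm$. Take $r$ to be a small constant times $e^{-\gamma_0n/2q}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
An ergodic automorphism of a nilmanifold induces an ergodic automorphism of the maximal torus factor. The eigenvalues of the latter are not roots of unity, so by Kronecker's theorem one of them is off the unit circle. Ergodic automorphisms are exponentially mixing for H\"older functions, by Lind \cite{Lind} for tori and by Gorodnik--Spatzier \cite{GoS} for compact nilmanifolds. Proposition~\ref{prop:affine} applies.
\end{proof}

The proposition also applies when $G$ is simple, noncompact and has finite center, and $f$ is the time-one map of a one-parameter subgroup whose adjoint action has an eigenvalue off the unit circle. Exponential mixing for these maps is in \cite{KM}. Volume preserving $C^2$ Anosov diffeomorphisms are equidistributing as well \cite{Dol}.

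\subsection{Schr\"odinger operators}

For a H\"older function $V:M\to\mathbb R$, consider the operators $(H_xu)_n=u_{n+1}+u_{n-1}+V(f^nx)u_n$ on $\ell^2(\mathbb Z)$. Their Lyapunov exponent $\mathcal L(E)$ is the top exponent of the cocycle
\[
A_E=\begin{pmatrix}E-V&-1\\1&0\end{pmatrix}.
\]

\begin{corollary}
Let $f$ be equidistributing. There is $\varepsilon>0$ such that, for every $\alpha$-H\"older $V$ with $\norm V_0\le\varepsilon$, the function $\mathcal L$ is continuous on $\mathbb R$ and pointwise H\"older continuous wherever it is positive.
\end{corollary}

\begin{proof}
For $V=0$ and $|E|\le2$, the norm of $A_E^n$ grows at most linearly, so \eqref{eq:bunch} holds with a single $N$. For small $\varepsilon$ it still holds when $\norm V_0\le\varepsilon$ and $|E|\le2+2\varepsilon$, and there Theorem~\ref{thm:A} applies. Energies with $|E|>2+\varepsilon$ are outside the spectrum, where $\mathcal L$ is real analytic by the Thouless formula.
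\end{proof}

\end{document}
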